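\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cond}{\mathfrak{f}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\disc}{disc}

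\begin{document}

\title[The rank of Jacobians over function fields]{Power-saving bounds for the rank of Jacobians over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field and $X$ a curve over $k(t)$, given by a plane equation of bounded degree whose coefficients are polynomials in $t$ of degree $d$ and logarithmic height $h$. The classical bound for the Mordell--Weil rank of its Jacobian is linear in $d$. We prove that the rank, modulo the constant part, is $O((d(h+\log d))^{2/3})$. For elliptic curves we obtain the exponent $1/2$, which proves Silverman's conjectural rank bound over $k(t)$ for minimal equations of height at most $d/(\log d)^2$. We also show that a non-isotrivial elliptic surface has rank $O(\sqrt{n\log n})$ over every unramified Galois cover of degree $n$ of its base defined over $k$, whatever the group. The results are unconditional. They come from the arithmetic Hodge index theorem and a concentration property of Betti forms.
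\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field, $C$ a smooth projective geometrically connected curve of genus $g_C$ over $k$, and $K=k(C)$. Let $A/K$ be an abelian variety of dimension $g$, with $K/k$-trace $(\tau,B)$. The group $A(K)/\tau B(k)$ is finitely generated by the Lang--N\'eron theorem, and we write $r(A)$ for its rank. When $A$ is the Jacobian of the generic fibre of a fibred surface, Hindry and Pacheco \cite{HP}, extending work of Nagao \cite{Na} and of Rosen and Silverman \cite{RS}, showed that Tate's conjecture expresses $r(A)$ as an average of Frobenius traces. We are concerned with how large this rank can be.

If $\cond(A)$ is the degree of the conductor, the Ogg--Shafarevich formula \cite{Ogg} gives
\begin{equation}\label{OS}
r(A)\le \cond(A)+4g\,g_C .
\end{equation}
This bound remains true over $\bar k$, so it makes no use of the arithmetic of $k$. Over a number field one expects to do better.

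\begin{conjecture}[Silverman {\cite[Conjecture 4]{Si3}}]\label{conjS}
For non-isotrivial elliptic curves $E/K$ one has $r(E)\ll \cond(E)/\log\cond(E)$, with a constant depending only on $k$ and $C$.
\end{conjecture}

\begin{notation}
The absolute values of a number field $L$ extend the usual ones of $\QQ$, and $\sum_v$ denotes the sum over its places \emph{with the weights} $[L_v:\QQ_v]/[L:\QQ]$. The height of a vector $y$ is $h(y)=\sum_v\log\max(1,\max_i|y_i|_v)$. The height of one or several polynomials is that of the vector of all their coefficients. We write $X\ll Y$ for $X=O(Y)$.
\end{notation}

We prove the following three theorems.

\begin{theorem}\label{thmA}
Let $F\in k[t][x,y]$ be irreducible over $k(t)$, of degree at most $m$ in $(x,y)$ and at most $d$ in $t$, where $d\ge1$. Let $J$ be the Jacobian of the smooth projective curve over $k(t)$ birational to $F=0$. Then
\[
r(J)\le c(k,m)\,\bigl(d\,(h(F)+\log 3d)\bigr)^{2/3}.
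\]
\end{theorem}

\begin{theorem}\label{thmB}
Let $E:y^2=x^3+ax+b$ be an elliptic curve over $k(t)$, where $a,b\in k[t]$ have degrees at most $4d$ and $6d$, and $d\ge1$. Then, with an absolute constant $c$,
\[
r(E)\le c\,\bigl([k:\QQ]\,d\,(h(a,b)+\log 3d)\bigr)^{1/2}.
\]
\end{theorem}

\begin{theorem}\label{thmC}
Let $E/k(C)$ be a non-isotrivial elliptic curve, $\xi_0$ a pole of its $j$-invariant, and $\Sigma\subset C(\bar k)$ a finite set. Let $C'\to C$ be a geometrically connected cover of degree $n$, defined over a finite extension $k'$ of $k$, Galois over $\bar k$ and unramified outside $\Sigma$. Let $e$ be its ramification index above $\xi_0$. Then
\[
\rank E(k'(C'))\le c(E,\Sigma)\,\bigl([k':\QQ]\,e\,n\log 2n\bigr)^{1/2}.
\]
\end{theorem}

\begin{remark}
In these three situations \eqref{OS} gives $O(d)$, $O(d)$ and $O(n)$. For integer coefficients bounded by a power of $d$, the first two theorems give $(d\log d)^{2/3}$ and $(d\log d)^{1/2}$, far below the bound of Conjecture \ref{conjS}. They improve on \eqref{OS} only for $h=o(\sqrt d)$ and $h=o(d)$ respectively. Thus we prove the conjecture in a range of heights (Corollary \ref{corS}) and not in general. The dependence on the number field is also essential to our method, which gives no new bound over $\bar k(t)$.
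\end{remark}

\begin{remark}
Silverman \cite{Si2,Si3} used Nagao's formula to bound ranks in cyclic and in unramified abelian covers, assuming Tate's conjecture. Pacheco \cite{Pa1} extended this to Jacobians by means of \cite{HP}. Ellenberg \cite{El} removed Tate's conjecture and allowed non-abelian groups, and Pacheco \cite{Pa2} did the same for abelian varieties; for abelian covers see also \cite{ab}. The bounds of Silverman, Pacheco and Ellenberg gain from the action of $\operatorname{Gal}(\bar k/k)$ on the covering group. They can be much stronger than Theorem \ref{thmC} when that action is large, and they are linear in $n$ when it is trivial.

For a curve with no such symmetry, the available tools have been reduction modulo a prime, with Brumer's bound \cite{Br}, and descent \cite{GL,BGL}. The problem is discussed in \cite{Ul2}. To our knowledge no power saving was known, even for elliptic curves over $\QQ(t)$ with coefficients in $\{0,\pm1\}$.
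\end{remark}

\section{Reduction modulo $p$ and equidistribution}

This section explains the method. Nothing in it is needed for the proofs.

Reduction at a fixed good prime, followed by Brumer's bound, gives a rank $O(d/\log d)$, and this cannot be improved. Indeed, Ulmer \cite{Ul1} proved that $y^2+xy=x^3-t^d$, an equation of height zero, has rank at least $(p^f-1)/2f$ over $\mathbb F_p(t)$ when $d=p^f+1$. We work instead at an archimedean place.

A section $P$ of positive height defines a probability measure on $C(\CC)$, its normalized Betti form. We compare two facts about these measures.
\begin{enumerate}
\item If there are $r$ independent sections and about $d$ singular fibres, then some real combination of the sections puts a mass $\gg r/d$ on a single piece of bounded hyperbolic area. This is Proposition \ref{conc}.
\item If the specializations of $P$ have canonical height zero at $N$ points of the base, then the measure of $P$ is close to a measure attached to these points, which does not depend on $P$. This follows from the arithmetic Hodge index theorem.
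\end{enumerate}
Together they bound $r$ (Proposition \ref{fund}). For elliptic curves, the singular fibres supply the points of height zero. For a general Jacobian we create such points by passing to the kernel of specialization at roots of unity, and we bound the loss of rank by a $2$-descent over cyclotomic fields.

The adelic line bundle attached to a section is due to DeMarco and Mavraki \cite{DM} for elliptic surfaces, following Tate and Silverman, and to Yuan and Zhang \cite{YZ} in general. Real combinations of sections and their Betti forms appear in \cite{DM2}. Fact (2) is a quantitative equidistribution statement in the manner of Favre and Rivera-Letelier \cite{FRL}; what matters here is that the error is uniform in $P$. The shape of Theorem \ref{thmB} is that of the Erd\H os--Tur\'an inequality \cite{ET}.

\section{Geometric tools}

In this section the ground field is $\CC$, and implied constants depend only on $g$.

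Let $A\to U$ be a holomorphic family of principally polarized abelian varieties of dimension $g$ over a Riemann surface. Let $V$ be the local system with fibres $H_1(A_t,\RR)=\Lie A_t$. It carries the flat Riemann form $\langle\,,\rangle$ and the Hodge norm $|v|^2=\langle v,iv\rangle$. A section $P$ has local logarithms $z$, which are holomorphic sections of $\Lie A$. We write $\beta$ for $z$ regarded as a smooth section of $V$. Two choices of $\beta$ differ by a flat section, so the forms
\[
\omega_P=d\beta,\qquad \mu_P=\langle\omega_P\wedge\omega_P\rangle
\]
are defined on all of $U$. Since $\omega_P$ is additive in $P$, they also make sense for $P\in A(U)\otimes\RR$.

In a flat real symplectic basis we have $z=\beta_1+\Pi\beta_2\in\CC^g$, where $\Pi$ is a holomorphic map to the Siegel half-space. Hence
\begin{equation}\label{omega}
\omega_P=dz-d\Pi\,(\im\Pi)^{-1}\im z .
\end{equation}
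So $\omega_P$ is $\CC$-linear, and $\mu_P=2|\omega_P(\partial/\partial x)|^2dx\,dy\ge0$ in a local coordinate $x+iy$. When $U$, $A$ and $P$ are algebraic,
\begin{equation}\label{mass}
\mu_P(U)=\hat h(P),
\end{equation}
where $\hat h$ is the N\'eron--Tate height over the function field for twice the principal polarization. See \cite{CDMZ} for $g=1$; in general this is the formula of \cite{Guo} for the line bundle recalled in Section \ref{arith}.

\begin{lemma}\label{disc}
Suppose that $U$ is the unit disc, with coordinate $w$. For every integer $l\ge0$ there is a subspace of $A(U)\otimes\RR$, of codimension at most $2gl$, on which the density of $\mu_P$ on $\{|w|\le1/16\}$ is $\ll4^{-l}\mu_P(U)$.
\end{lemma}

\begin{proof}
Choose the basis so that $\Pi(0)=iI$. By the Schwarz lemma, $\Pi$, $\Pi'$ and $(\im\Pi)^{-1}$ are bounded on $\{|w|\le1/2\}$. Subtracting a constant from $\beta$ keeps $z$ holomorphic and does not change $\omega_P$.

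First normalize $\beta$ to have mean zero on $\{|w|<1/2\}$. The Poincar\'e inequality bounds the $L^2$ norm of $z$ on that disc by $O(\mu_P(U)^{1/2})$. So $z$ and $\beta$ are $O(\mu_P(U)^{1/2})$ on $\{|w|\le1/4\}$. The same then holds with the normalization $\beta(0)=0$, which we now adopt. That $z$ vanish to order greater than $l$ at $0$ amounts to $2gl$ real linear conditions on $P$. Under these conditions, $z$ and $z'$ are $O(2^{-l}\mu_P(U)^{1/2})$ on $\{|w|\le1/16\}$. We conclude by \eqref{omega}.
\end{proof}

The next proposition is uniform in the conformal structure of $U$.

\begin{proposition}\label{conc}
Let $U$ be the complement of a finite set in a compact Riemann surface $C$, with Euler characteristic $-\chi<0$. Let $A\to U$ be a principally polarized abelian scheme and $\Gamma$ a finitely generated group of algebraic sections. Let $r$ be the rank of the quadratic form $\hat h$ on $\Gamma\otimes\RR$, and let $\nu$ be a signed measure on $C$ of total variation at most $3$.

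If $r$ exceeds a constant depending only on $g$, there are $P\in\Gamma\otimes\RR$ with $\hat h(P)=1$ and a smooth function $\varphi:C\to[0,1]$ such that
\[
\int_C|\nabla\varphi|^2\ll1,\qquad \int_C\varphi\,d(\mu_P-\nu)\gg\frac r\chi .
\]
\end{proposition}

\begin{proof}
Give $U$ its complete hyperbolic metric, of area $2\pi\chi$. Fix a small absolute constant $\epsilon$, and let $U_0$ be the set of points where the injectivity radius is at least $\epsilon$. By the collar lemma \cite[Chapter 4]{Bu}, $U\setminus U_0$ consists of $O(\chi)$ annuli and cusp neighbourhoods, at mutual distance at least $1$. Each is bounded by one or two closed curves of bounded length.

A maximal $\epsilon/20$-separated subset of $U_0$ gives a covering of $U_0$ by $O(\chi)$ discs $B_i$ of radius $\epsilon/20$. The concentric disc of radius $\epsilon$ is embedded. When it is identified with the unit disc, $B_i$ lies in $\{|w|\le1/16\}$.

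Call \emph{piece} any one of the discs $B_i$, the annuli and the cusp neighbourhoods. For each piece $\Omega$ choose a smooth $\varphi_\Omega:U\to[0,1]$ with bounded gradient, equal to $1$ within distance $2\epsilon$ of $\Omega$ and to $0$ beyond distance $3\epsilon$. It is constant near each puncture, so it extends to $C$. We have
\begin{equation}\label{cutoff}
\int|\nabla\varphi_\Omega|^2\ll1,\qquad\sum_\Omega\varphi_\Omega\ll1 .
\end{equation}

We claim that for every piece $\Omega$ and every $l\ge0$ there is a subspace of $\Gamma\otimes\RR$, of codimension $\ll l+1$, on which
\begin{equation}\label{claim}
\mu_P(\Omega)\ll4^{-l}\int\varphi_\Omega\,d\mu_P .
\end{equation}
For a disc this is Lemma \ref{disc}. Let $\Omega$ be an annulus or a cusp neighbourhood. A boundary curve $\gamma$ of $\Omega$ meets $O(1)$ discs $B_i$. Imposing the conditions of Lemma \ref{disc} for each of them, we get $|\omega_P|^2\ll4^{-l}\int\varphi_\Omega\,d\mu_P$ along $\gamma$. Cut $\gamma$ at a point $p$, trivialize $V$ along the resulting interval, and impose the $2g$ further conditions $\int_\gamma\omega_P=0$. By the Schwarz lemma, parallel transport along $\gamma$ changes the Hodge norm by a bounded factor. So every primitive $\beta$ of $\omega_P$ satisfies
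\begin{equation}\label{bdry}
\Bigl|\int_\gamma\langle\beta,\omega_P\rangle\Bigr|=\Bigl|\int_\gamma\langle\beta-\beta(p),\omega_P\rangle\Bigr|\ll4^{-l}\int\varphi_\Omega\,d\mu_P .
\end{equation}
On an annulus, the condition $\int_\gamma\omega_P=0$ provides a single-valued primitive $\beta$. Since $\mu_P=d\langle\beta,\omega_P\rangle$, Stokes' formula and \eqref{bdry} give \eqref{claim}.

On a cusp neighbourhood there is always a single-valued primitive of bounded Hodge norm. It suffices to see this for $P\in\Gamma$. After a cyclic cover of the cusp, $A$ is semistable and a multiple of $P$ meets the identity component of the N\'eron model. Near the puncture this multiple is the exponential of a holomorphic section of the Lie algebra of that model. Such a section has bounded Hodge norm, since $\im\Pi$ is bounded below in a semistable degeneration. Averaging over the cyclic group gives the primitive. Now $\omega_P$ is square integrable and the lengths of the horocycles tend to $0$. By Cauchy--Schwarz, the integral of $\langle\beta,\omega_P\rangle$ tends to $0$ along some sequence of horocycles approaching the puncture. Stokes' formula again gives \eqref{claim}.

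Let $W\subset\Gamma\otimes\RR$ be a subspace of dimension $r$ on which $\hat h$ is a Euclidean structure. Let $Q_\Omega$ be the quadratic form $P\mapsto\mu_P(\Omega)$ on $W$, and let $M_\Omega$ be the maximum of $\int\varphi_\Omega\,d\mu_P$ on the unit sphere of $W$. The eigenvalues of $Q_\Omega$ are at most $M_\Omega$. By \eqref{claim} and the minimax principle, all but $O(l+1)$ of them are $\ll4^{-l}M_\Omega$. Hence $\Tr Q_\Omega\ll M_\Omega$. The pieces cover $U$, so \eqref{mass} gives
\[
r\le\sum_\Omega\Tr Q_\Omega\ll\sum_\Omega M_\Omega .
\]
By \eqref{cutoff}, $\sum_\Omega\bigl|\int\varphi_\Omega\,d\nu\bigr|\ll1$. For $r$ large we deduce that $\sum_\Omega(M_\Omega-\int\varphi_\Omega\,d\nu)\gg r$. This sum has $O(\chi)$ terms, so one of them is $\gg r/\chi$.
\end{proof}

\section{Arithmetic tools}\label{arith}

We return to a curve $C$ over a number field $k$. Let $U\subset C$ be open, with geometric Euler characteristic $-\chi<0$, and let $A\to U$ be a principally polarized abelian scheme of relative dimension $g$. The height $\hat h$ is positive definite on $(A(K)/\tau B(k))\otimes\RR$; see \cite[\S9]{Co}. We work over a finite extension $L$ of $k$, which we enlarge when needed. Intersection numbers are divided by $[L:\QQ]$. At a finite place $v$, analytic spaces are those of Berkovich over $\CC_v$.

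Let $\Theta$ be the pull-back of the Poincar\'e bundle along the graph of the polarization. By \cite[\S6.1]{YZ}, it extends to a nef adelic line bundle $\overline\Theta$ with $[2]^*\overline\Theta=4\overline\Theta$, which induces the canonical metrics on the fibres. For a section $P$ put $D_P=P^*\overline\Theta$, and let $\mu_{P,v}$ be its curvature at $v$. We use the following known facts.
\begin{enumerate}
\item[(H1)] $D_P$ has degree $\hat h(P)$, and $D_P^2\ge0$. Its height $h_{D_P}(\xi)$ at $\xi\in U(\bar k)$ is the N\'eron--Tate height of $P(\xi)$. At an infinite place, $\mu_{P,v}$ is the Betti form $\mu_P$.
\item[(H2)] If $g=1$ and $\hat h(P)>0$, then $D_P$ extends to a $\QQ$-divisor on $C$ with a continuous semipositive adelic metric and self-intersection zero. Its Green functions are $t\mapsto2\lambda_v(P(t))$, where $\lambda_v$ is the N\'eron local height \cite[Theorem 1.1 and \S4]{DM}.
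\item[(H3)] An integrable adelic line bundle of degree zero has self-intersection at most $0$. This is the theorem of Faltings and Hriljac \cite{Fa}, extended by passage to the limit.
\end{enumerate}
If $\hat\xi$ is the divisor $\xi$ equipped with Green functions $\eta_v$, then
\begin{equation}\label{inter}
D_P\cdot\hat\xi=h_{D_P}(\xi)+\sum_v\int\eta_v\,d\mu_{P,v}.
\end{equation}
For $g>1$ we use this only when the $\eta_v$ have compact support in $U_v^{\mathrm{an}}$ and come from a model for almost all $v$. It then follows from the formula for the models approximating $D_P$. Likewise, the intersection of $D_P$ with a smooth function on $C(\CC)$ is given by integration against $\mu_P$, because by \eqref{mass} no mass escapes to the punctures.

\begin{definition}
An \emph{adelic disc} at $\xi\in C(L)$ consists of open neighbourhoods $\DD_v\subset C_v^{\mathrm{an}}$ of $\xi$ and isomorphisms $u:\DD_v\to\{|u|<\exp(-s_v)\}$, with $u(\xi)=0$ and $s_v\ge0$, subject to two conditions. First, up to roots of unity, $du(\xi)$ is an $L$-rational cotangent vector independent of $v$. Second, for almost all $v$ we have $s_v=0$, and $\DD_v$ is the residue disc of $\xi$ in a fixed model of $C$. The \emph{depth} of the disc is $\rho=\sum_vs_v$.
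\end{definition}

After an arbitrarily small shrinking we may, and always do, assume that the radius lies in $|\CC_v^\times|$ for finite $v$, and that $u$ extends injectively to a neighbourhood of $\overline{\DD}_v$ for infinite $v$.

\begin{definition}\label{null}
Let $\Gamma$ be a subgroup of $A(K)$. An adelic disc at $\xi$ is \emph{null for} $\Gamma$ if it is of one of the following types. For $g>1$ we also require that it be relatively compact in $U_v^{\mathrm{an}}$ for all $v$.
\begin{enumerate}
\item[(a)] For every $P\in\Gamma$ with $\hat h(P)>0$ we have $h_{D_P}(\xi)=0$, and $\mu_{P,v}(\DD_v)=0$ for all finite $v$. For infinite $v$, the pull-back of $A$ by $u=w^{12}$ extends to a smooth family of abelian varieties over the whole disc.
\item[(b)] $A$ is an elliptic curve whose $j$-invariant has a pole of order $\kappa$ at $\xi$. For every $v$, the pull-back of $A$ by $u=w^2$ is, over the punctured disc, a Tate curve whose parameter satisfies $|q|=|u|^\kappa$.
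\end{enumerate}
\end{definition}

\begin{lemma}\label{green}
Given a null disc of depth $\rho$ at $\xi$, there is an integrable adelic divisor $\hat\xi=(\xi,(\eta_v))$ such that $\eta_v$ vanishes outside $\DD_v$, its curvature has total variation at most $3$, and
\[
\hat\xi^{\,2}\ge-5\rho-O_g(1),\qquad D_P\cdot\hat\xi\le0\quad\text{for all }P\in\Gamma\text{ with }\hat h(P)>0 .
\]
\end{lemma}

\begin{proof}
Fix $v$ and put $\sigma=-\log|u|$. For $s\ge s_v$ let $G_s=\max(0,\sigma-s)$ on $\DD_v$, extended by zero. This is a Green function for $\xi$. Its curvature is the uniform probability measure on the circle $\sigma=s$, or the Dirac mass at the corresponding Berkovich point. We take
\[
\eta_v=2G_{s'_v}-G_{s_v},
\]
where $s_v'=2s_v$ in type (b). In type (a) we take $s'_v=s_v$ for finite $v$, and $s'_v=s_v+c$ for infinite $v$, with $c=c(g)$ chosen below.

At $\xi$ the function $\eta_v+\log|u|$ has the value $s_v-2s'_v$. The integral of $\eta_v$ against its own curvature is $2(s_v-s'_v)$. Hence $\hat\xi^{\,2}=\sum_v(3s_v-4s_v')\ge-5\rho-4c$.

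Put $\Psi(s)=\int G_s\,d\mu_{P,v}$. By \eqref{inter}, it remains to prove that $h_{D_P}(\xi)=0$ and that $2\Psi(s'_v)\le\Psi(s_v)$ for every $v$.

In type (a) only the infinite places need an argument. Let $m(s)=\mu_P(\sigma>s)$, so that $\Psi(s)=\int_s^\infty m$. Apply Lemma \ref{disc} with $l=0$ to the $w$-disc above $\{\sigma>s_v+1\}$. It gives $m(s_v+1+s)\ll\exp(-s/6)\,m(s_v+1)$ for $s\ge0$. So $2\Psi(s_v+c)\le m(s_v+1)\le\Psi(s_v)$ if $c$ is large enough.

In type (b), the lifts of $P$ to $\mathbb G_m$ form a covering space of the punctured $w$-disc with group $q^\ZZ$. Since $P$ is algebraic, there is a lift $\varpi$ near the puncture, meromorphic at $w=0$. The inclusion of a small punctured disc is a homotopy equivalence, so $\varpi$ extends to the whole punctured disc. We can therefore write
\[
\log|\varpi|=\alpha\log|q|+f,
\]
with $\alpha\in\QQ$ and $f$ the logarithm of the absolute value of an invertible function, up to a rational factor. In particular $f$ is harmonic on the disc. Tate's formula \cite[VI.3.4 and VI.4.2]{Si1} reads
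\[
2\lambda_v(P)=-\frac{(\log|\varpi|)^2}{\log|q|}+\log|\varpi|-\frac16\log|q|-2\log|\theta|,
\]
where $\theta=(1-\varpi)\prod_{n\ge1}(1-q^n\varpi)(1-q^n/\varpi)$. Substituting, we find
\begin{equation}\label{tate}
2\lambda_v(P)=\frac{f^2}{\kappa\sigma}+(1-2\alpha)\log|\varpi|+\Bigl(\alpha^2-\frac16\Bigr)\log|q|-2\log|\theta| .
\end{equation}

The first term tends to $0$ at $\xi$. In an algebraic local parameter, $q$, $\varpi$ and $\theta$ are Laurent series with algebraic coefficients, which we may take independent of $v$: they come from the Tate uniformization over the field of formal Laurent series. The product formula, applied to their leading coefficients, gives $h_{D_P}(\xi)=0$.

By \eqref{tate}, $f^2/(\kappa\sigma)$ is a continuous potential for $\mu_{P,v}$ that vanishes at $\xi$. Jensen's formula shows that $\kappa s\,\Psi(s)$ is the mean of $f^2$ on the circle $\sigma=s$. Since $f^2$ is subharmonic, this mean does not increase with $s$. Thus $2\Psi(2s)\le\Psi(s)$ for $s>s_v$, and by continuity for $s=s_v$.
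\end{proof}

All three theorems rest on the following inequality.

\begin{proposition}\label{fund}
Let $\Gamma\subset A(k(C))$ be a subgroup, and let $r$ be the rank of $\hat h$ on $\Gamma\otimes\RR$. Suppose that $N\ge1$ points of $C(\bar k)$ carry null discs for $\Gamma$, pairwise disjoint at every place, whose depths add up to $\rho$. Then
\[
r\ll_g1+\frac\chi N\sqrt{[k:\QQ]\,(\rho+N)} .
\]
\end{proposition}

\begin{proof}
Replacing $k$ by $k(i)$, we may assume that $k$ is totally complex. Let $\widehat T$ be the average of the $N$ divisors $\hat\xi$ of Lemma \ref{green}. The discs are disjoint, so these divisors are mutually orthogonal. Hence $\widehat T$ has degree $1$ and
\[
-\widehat T^{\,2}\ll(\rho+N)/N^2 .
\]

Fix an embedding $k\subset\CC$. The places of $L$ above it have total weight $b=2/[k:\QQ]$. At each of them we have the same Riemann surface $C(\CC)$. For $P\in\Gamma$ we also have the same Betti form $\mu_P$, because $P$ is defined over $k$. Let $\nu$ be the average of the curvatures of $\widehat T$ at these places.

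Let $\varphi$ be a smooth function on $C(\CC)$. View it as an adelic divisor with underlying divisor $0$, equal to $\varphi$ at these places and to $0$ at the others. For $P\in\Gamma$ with $\hat h(P)>0$ put $D=D_P/\hat h(P)$ and $\mu=\mu_P/\hat h(P)$. We have $D^2\ge0$ and $D\cdot\widehat T\le0$. By (H3), for every real $a$,
\[
0\ge(D-\widehat T+a\varphi)^2\ge\widehat T^{\,2}+2ab\int\varphi\,d(\mu-\nu)-\frac{a^2b}{2\pi}\int|\nabla\varphi|^2 .
\]
Optimizing in $a$ gives
\[
\Bigl(\int\varphi\,d(\mu-\nu)\Bigr)^2\ll[k:\QQ]\,\frac{\rho+N}{N^2}\int|\nabla\varphi|^2 .
\]
By homogeneity and continuity, this holds for all $P\in\Gamma\otimes\RR$ with $\hat h(P)>0$. We conclude by choosing $P$ and $\varphi$ as in Proposition \ref{conc}.
\end{proof}

We now turn to the construction of null discs of controlled depth.

\begin{definition}
Let $S\ge1$. A series $f\in L[[w]]$ has \emph{size at most} $S$ if there are positive numbers $R_v\le1\le B_v$, equal to $1$ for almost all $v$, such that $f$ converges and satisfies $|f|_v\le B_v$ on $\{|w|_v<R_v\}$, and $\sum_v\log(B_v/R_v)\le S$.
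\end{definition}

\begin{lemma}\label{size}
Let $f_1,\dots,f_n$ have size at most $S$. Implied constants may depend on $n$.
\begin{enumerate}
\item $h(f_i(0))\le S$, and a fixed polynomial in the $f_i$ has size $\ll S$.
\item Let $0<\varepsilon_v\le1$ be equal to $1$ for almost all $v$, with $-\sum_v\log\varepsilon_v\ll S$. Then $|f_i-f_i(0)|_v<\varepsilon_v$ on an adelic disc of depth $\ll S$ with coordinate $w$.
\item If $f_i(0)\ne0$, then $1/f_i$ has size $\ll S$.
\item If $y\in L[[w]]$ is a root of $Y^n+f_1Y^{n-1}+\dots+f_n$ which is simple at $w=0$, then $y$ has size $\ll S$.
\item If $f\in L[t]$ has degree at most $d$ and vanishes to order at least $l$ at $\xi\in L$, then $w^{-l}f(\xi+w)$ has size $\ll h(f)+d\,h(\xi)+(l+1)\log3d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear. The Schwarz lemma gives $|f_i-f_i(0)|_v\le2B_v|w|_v/R_v$, without the factor $2$ at finite places. This proves (2). For (3), apply (2) with $\varepsilon_v=\min(1,|f_i(0)|_v)$, halved at the infinite places, and use $h(1/f_i(0))=h(f_i(0))$.

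For (4), note that $h(y(0))\ll S$, and substitute $Y=y(0)+Z$. After division by the coefficient of $Z$, the equation becomes $Z=b_0+\sum_{j\ge2}b_jZ^j$. Here $b_0(0)=0$, and the $b_j$ have size $\ll S$ by (1) and (3). Let $B_v$ bound the $b_j$. By (2) we may arrange that $|b_0|_v<1/B_v$ at finite places and $|b_0|_v<1/(8n^2B_v)$ at infinite places. Iteration from $Z=0$ then converges to a solution with $|Z|_v\le1$.

For (5), the coefficient of $w^j$ in $f(\xi+w)$ is bounded by the largest coefficient of $f$ times $\max(1,|\xi|_v)^d$, with an additional factor $(d+1)^{j+1}$ at infinite places. Take $R_v=1$ at finite places and $R_v=1/(2d+2)$ at infinite places.
\end{proof}

\begin{lemma}\label{flat}
Let $Z\subset\Aff^n_\QQ$ be a closed subvariety, $\mathcal X\to Z$ a smooth projective relative curve, and $\mathcal J=\Pic^0_{\mathcal X/Z}$. Let $\Phi\in Z(L[[w]])$ have coordinates of size at most $S$. Then $\Phi$ converges and is bounded on an adelic disc of depth $\ll_{\mathcal X}S$ with the following property. If $v$ is finite and $P$ is a section of $\Phi^*\mathcal J$ over the ring of bounded functions on $\DD_v$ with coefficients in a finite extension of $L_v$, then the canonical metric on $P^*\Theta$ has zero curvature on $\DD_v$.
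\end{lemma}

\begin{proof}
Locally for the \'etale topology on $Z$, the curve $\mathcal X$ is a disjoint union of curves with geometrically connected fibres, each with three disjoint sections and a level $15$ structure. By \cite[2.24]{dJ}, it is then pulled back from a semistable curve $\mathcal Y$ over a projective $\ZZ$-scheme $\mathcal M\subset\PP^N_\ZZ$. So $Z$ is covered by finitely many schemes $Z'$, each standard \'etale over a principal open subset of $Z$, over which $\mathcal X$ is pulled back by a morphism to a standard affine chart of $\mathcal M$.

Lift $\Phi$ to one of the $Z'$. By Lemma \ref{size}(1), (3) and (4), the coordinates of the lift have size $\ll S$. So do those of its image $(1:f_1:\dots:f_N)$ in $\mathcal M$. Choose an adelic disc of depth $\ll S$ on which all these series are bounded and $|f_i-f_i(0)|_v<1$ for all $i$.

Fix a finite $v$. Over a finite extension of $L_v$, with ring of integers $\mathcal O$ and uniformizer $\pi$, rescale $w$ so that $\DD_v$ is the unit disc. Put $\mathcal R=\mathcal O[[w]]$; the ring of bounded functions is $\mathcal R[1/\pi]$. Dividing the projective coordinates by one with largest constant term, we obtain a morphism $\Spec\mathcal R\to\mathcal M$. Thus $\Phi^*\mathcal X$ extends to a semistable curve over $\mathcal R$, smooth over $\mathcal R[1/\pi]$. Enlarging $\mathcal O$, we may assume that its closed fibre is split.

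Since $\mathcal R$ is factorial, each node has a local equation $XY=\pi^l$. The usual blow-ups produce a regular semistable model $\mathcal Y'$ whose nodes have equation $XY=\pi$. Every node persists along $\pi=0$. So the irreducible components of the divisor $\pi=0$ on $\mathcal Y'$ correspond to those of the closed fibre, and their degrees on the latter are given by the Laplacian of the dual graph.

Represent $P$ by a divisor on the generic fibre and take its closure in $\mathcal Y'$. A positive multiple of this closure, corrected by components of $\pi=0$, has degree zero on every component of the closed fibre. Replacing $P$ by a multiple, we may therefore assume that it is a section of the semi-abelian scheme $\mathcal G=\Pic^0_{\mathcal Y'/\mathcal R}$; see \cite[9.4]{BLR}.

As $\mathcal G$ is regular, $\Theta$ extends to a rigidified line bundle on $\mathcal G$. The isomorphism $[2]^*\Theta\simeq\Theta^{\otimes4}$ extends too, because the divisor $\pi=0$ of $\mathcal G$ is irreducible and principal. So at integral points of $\mathcal G$ the canonical metric is the metric of this model. Finally $P^*\Theta$ is free over the local ring $\mathcal R$, and a generator has norm $1$ on all of $\DD_v$.
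\end{proof}

We end this section with two lemmas of a classical kind. The second is a variant of a theorem of Dwork and Robba \cite{DR}.

\begin{lemma}\label{descent}
Let $A_0$ be an abelian variety of dimension $g$ over a number field $L$. Then
\[
\rank A_0(L)\ll_g[L:\QQ]+\log|\disc L|+\sum_{\mathfrak p\ \mathrm{bad}}\log N\mathfrak p .
\]
\end{lemma}

\begin{proof}
The field $L'=L(A_0[2])$ has bounded degree over $L$ and is ramified only above $2$ and the bad primes. By the Dedekind--Hensel bound for the different, $\log|\disc L'|$ is $\ll$ the right side. So is the number $s$ of primes of $L'$ above $2$ or a bad prime. Kummer theory gives
\[
\rank A_0(L')\le2g\bigl(s+[L':\QQ]+\dim_{\mathbb F_2}\operatorname{Cl}(L')[2]\bigr),
\]
and Minkowski's bound gives $\log\#\operatorname{Cl}(L')\ll\log|\disc L'|+[L':\QQ]$.
\end{proof}

\begin{lemma}\label{split}
An \'etale torsor under a finite group of order $n$, over an open disc of radius $R$ over $\CC_p$, is trivial over the concentric open disc of radius $R\,|n|_p^2$.
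\end{lemma}

\begin{proof}
Restrict the torsor to a closed disc of radius $R'<R$, and let $\mathcal H$ be the completed residue field at its Gauss point. After extending scalars, choose a generic point $t_0$, so that the open disc $\DD$ of centre $t_0$ and radius $R'$ lies over the Gauss point. The fibre over $\mathcal H$ is induced from a Galois extension of $\mathcal H$. Its wild inertia group has order $p^l$ dividing $n$.

Every nonzero $f\in\mathcal H$ satisfies $|f-f(t_0)|<|f(t_0)|$ on $\DD$. By Hensel's lemma, the maximal tame subextension therefore embeds in the ring of functions on $\DD$. So over $\DD$ the torsor is induced from a group of order $p^l$. A $\ZZ/p$-torsor over a closed disc is obtained by extracting a $p$-th root of a unit. It becomes trivial on the open disc whose radius is smaller by the factor $|p|^{p/(p-1)}\ge|p|^2$. By induction on $l$, our torsor is trivial on $\{|t-t_0|<R'|n|_p^2\}$.

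The functions on the torsor form a differential module without singularities on the closed disc. We have shown that its generic radius of convergence is at least $R'|n|_p^2$. By Dwork's transfer theorem \cite[Theorem 9.6.1]{Ke}, it has a basis of horizontal sections on the open disc of that radius about the centre. Horizontal sections are locally constant functions, so the torsor is trivial there. Now let $R'$ tend to $R$.
\end{proof}

\section{Proof of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}

\begin{proof}[Proof of Theorem \ref{thmA}]
Put $H=h(F)+\log3d$. Implied constants depend on $k$ and $m$.

\emph{A universal family.} In the affine space of polynomials of degree at most $m$ in $(x,y)$, the nonconstant squarefree ones form a constructible set. In characteristic zero, the smooth model of a curve over the generic point of a variety spreads out. By noetherian induction, this set is a finite union of varieties $Z=\overline Z\setminus\{\delta_Z=0\}$ over $\QQ$, with $\overline Z$ closed and $\delta_Z$ a polynomial, over each of which the smooth models form a smooth projective family. We embed $Z$ as a closed subvariety of affine space by adding the coordinate $1/\delta_Z$.

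The polynomial $F$ is a $k(t)$-point $\Phi$ of one of these $Z$. Then $\delta=\delta_Z(F)\in k[t]$ is nonzero, of degree $\ll d$ and height $\ll H$. Let $U\subset\Aff^1$ be the complement of the zeros of $t(t-1)\delta$. The Jacobian extends to an abelian scheme over $U$, and $1\le\chi\ll d$. By \eqref{OS} we have $r(J)\ll d$, so we may assume that $H\le\sqrt d$. Put
\[
M=(d^2/H)^{1/3},\qquad\text{so that }\sqrt d\le M\le d .
\]

\emph{The points.} There are $\gg c_1^2M^2\ge c_1^2d$ roots of unity of order at most $c_1M$. If $c_1$ is a large enough constant, at least $M$ of them lie in $U$. Each Galois orbit among them has at most $c_1M$ elements. Taking a union of orbits, we obtain a set $T\subset U(\bar k)$ of such roots of unity, stable under $\operatorname{Gal}(\bar k/k)$, whose cardinality $N$ satisfies $M\le N\le(c_1+1)M$.

\emph{Specialization.} For $\zeta\in T$ we have $h(\Phi(\zeta))\ll H$. The family over $Z$ spreads out over $\ZZ[1/c_2]$ for some integer $c_2$. So the fibre $J_\zeta$ has good reduction at every prime of $k(\zeta)$ that does not divide $c_2$ and at which $\Phi(\zeta)$ is integral. It follows that
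\[
\sum_{\mathfrak p\ \mathrm{bad}}\log N\mathfrak p\ll[k(\zeta):\QQ]\,H .
\]
Also $\log|\disc k(\zeta)|\ll[k(\zeta):\QQ]\log3d$. Lemma \ref{descent} gives $\rank J_\zeta(k(\zeta))\ll[k(\zeta):\QQ]\,H$. Let
\[
\Gamma=\{P\in J(k(t)):P(\zeta)=0\text{ for all }\zeta\in T\}.
\]
It suffices to impose the condition at one point of each Galois orbit. Hence
\begin{equation}\label{corank}
\rank\bigl(J(k(t))/\Gamma\bigr)\ll NH .
\end{equation}

\emph{The discs.} For $\zeta\in T$, the coordinates of $\Phi(\zeta+w)$ have size $\ll H$, by Lemma \ref{size}(5) and (3). Lemma \ref{flat} gives an adelic disc at $\zeta$ of depth $\ll H$.

Two distinct roots of unity of order at most $c_1M$ are at archimedean distance at least $(c_1M)^{-2}$. Their $p$-adic distance is $1$ for $p>c_1M$, and at least $p^{-1/(p-1)}$ otherwise. So we can make the discs disjoint, and keep them away from $0$ and $1$, while increasing each depth by
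\[
\ll\log(3c_1M)+\sum_{p\le c_1M}\frac{\log p}{p-1}\ll H .
\]
For $P\in\Gamma$ we have $h_{D_P}(\zeta)=0$ by (H1). The discs are therefore null for $\Gamma$, of type (a), with total depth $\ll NH$. Proposition \ref{fund} and \eqref{corank} give
\[
r(J)\ll MH+d\sqrt{H/M}\ll(dH)^{2/3}.\qedhere
\]
\end{proof}

For the other two theorems we need discs of type (b).

\begin{lemma}\label{pole}
Let $E:y^2=x^3+ax+b$ be an elliptic curve over $k(C)$, put $\Delta=4a^3+27b^2$, and let $\xi$ be a pole of $j$. Let $z\in L(C)$ be the coordinate of an adelic disc at $\xi$ of depth at most $S$. Suppose that $a=z^\alpha a_1$, $b=z^\beta b_1$ and $\Delta=z^\delta\Delta_1$, where $a_1,b_1,\Delta_1\in L[[z]]$ have nonzero constant terms and size at most $S$. Then this disc contains an adelic disc of type \textup{(b)} and depth $\ll S$.
\end{lemma}

\begin{proof}
Write $1/j=z^\kappa f$ with $\gamma=f(0)\ne0$. By Lemma \ref{size}, $f$ has size $\ll S$. Let $\varepsilon_v$ be $|4|_v$ at finite places and a small absolute constant at infinite places. By the same lemma there is a subdisc $\{|z|_v<R_v\}$ of depth $\ll S$ on which $|\gamma z^\kappa|_v<\varepsilon_v$, and on which $f/\gamma$, $a_1/a_1(0)$ and $b_1/b_1(0)$ are at distance less than $\varepsilon_v$ from $1$.

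On this subdisc the Tate parameter $q=1/j+744/j^2+\cdots$ converges. The curve $E$ is the quadratic twist of the Tate curve by a constant times $ab\,c_4(q)c_6(q)$, where $c_4(q)$ and $-c_6(q)$ lie in $1+q\ZZ[[q]]$. By the choice of $\varepsilon_v$, this function becomes a square once $z$ does.

At finite places put $u=\gamma^{1/\kappa}z$. Then $|q|=|u|^\kappa$, and the radius is $|\gamma|_v^{1/\kappa}R_v\le1$. At infinite places put $u=q^{1/\kappa}$, which is $\gamma^{1/\kappa}z$ times a function close to $1$. It is injective on $\{|z|<R_v/2\}$, and we take for $\DD_v$ the part of that disc where $|u|<|\gamma|_v^{1/\kappa}R_v/8$. By the product formula the depth is $\log8-\sum_v\log R_v\ll S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $H=h(a,b)+\log3d$ and $\Delta=4a^3+27b^2$. Implied constants are absolute. Let $\Sigma\subset\PP^1(\bar k)$ be the set of places of bad reduction. If $\#\Sigma\le2$, then $r(E)\le4$ by \eqref{OS}. Otherwise take $U=\PP^1\setminus\Sigma$ and $T=\Sigma\setminus\{\infty\}$, so that $1\le\chi\le N=\#T\le12d$. We construct null discs for $\Gamma=E(k(t))$ at the points of $T$.

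For $\xi\in T$ put $z=t-\xi$, and write $a=z^\alpha a_1$, $b=z^\beta b_1$, $\Delta=z^\delta\Delta_1$ with $a_1,b_1,\Delta_1$ nonzero at $z=0$. If $a$ or $b$ is the zero polynomial, we omit it. By Lemma \ref{size}(5), these three series have size $\ll S_\xi$, where
\[
S_\xi=H+d\,h(\xi)+(\alpha+\beta+\delta)\log3d .
\]
The points of $T$ are roots of $\Delta$, so $\sum_{\xi\in T}h(\xi)\le h(\Delta)+\log(12d+1)\ll H$. The sum of the numbers $\alpha+\beta+\delta$ is at most $22d$. Therefore
\begin{equation}\label{total}
\sum_{\xi\in T}S_\xi\ll dH .
\end{equation}

Start with discs of depth $\ll S_\xi$ on which $\Delta_1$ has no zero. None of them contains the centre of another. So they are disjoint at finite places, and become disjoint at infinite places when the radii are halved. If $\xi$ is a pole of $j$, Lemma \ref{pole} gives a null subdisc of depth $\ll S_\xi$.

Suppose that $j$ is finite at $\xi$. Then $3\alpha\ge\delta$ and $2\beta\ge\delta$, and $12\nmid\delta$ because the reduction is bad. Put $z=w^{12}$. The triple $\Phi=(w^{-4\delta}a,\,w^{-6\delta}b,\,1/\Delta_1)$ consists of power series in $w$ of size $\ll S_\xi$. It is a point of the variety
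\[
Z=\{(a,b,c):(4a^3+27b^2)c=1\},
\]
and it pulls back the universal Weierstrass curve to a smooth model of $E$. Lemma \ref{flat} gives a subdisc of depth $\ll S_\xi$ over which this model is smooth, and on which $\mu_{P,v}=0$ for all $P\in\Gamma$ and all finite $v$.

The construction of $D_P$ in (H2) commutes with the base change $z=w^{12}$. So $h_{D_P}(\xi)$ is the N\'eron--Tate height of the value of $P$ in the smooth fibre at $w=0$. A generator of the Galois group of $z=w^{12}$ acts on that fibre by $(x,y)\mapsto(\zeta^{2\delta}x,\zeta^{3\delta}y)$, with $\zeta$ a primitive twelfth root of unity. This automorphism is nontrivial and fixes the value of $P$, which is therefore a torsion point. Hence $h_{D_P}(\xi)=0$, and the subdisc is null of type (a).

By \eqref{total} the total depth is $\ll dH$. Since $\chi\le N\le12d$, Proposition \ref{fund} gives $r(E)\ll\sqrt{[k:\QQ]\,dH}$.
\end{proof}

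\begin{proof}[Proof of Theorem \ref{thmC}]
Enlarge $\Sigma$ so that it is stable under $\operatorname{Gal}(\bar k/k)$, contains the places of bad reduction, and has at least three points. The preimage $U'\subset C'$ of $C\setminus\Sigma$ has $1\le\chi\ll n$.

By Eisenstein's theorem, the expansion of a rational function in a local parameter at $\xi_0$ has finite size. So Lemma \ref{pole} gives a disc of type (b) at $\xi_0$, and we may assume that it contains no other point of $\Sigma$. Its coordinate $u$ and its depth $\rho_0=\sum_vs_v$ do not depend on $C'$.

Pull the cover back by $u=u'^{\,e}$ to the disc $\{|u'|<\exp(-s_v/e)\}$, and normalize. By Abhyankar's lemma the result is an \'etale torsor under a group of order $n$. At infinite places it is trivial. At a finite place it is trivial once the radius is multiplied by $|n|_v^2$, by Lemma \ref{split}. The group of $e$-th roots of unity permutes its $n$ sheets freely, because the ramification index is exactly $e$. So the preimage in $C'$ of the smaller $u$-disc is a disjoint union of $N=n/e$ discs, one at each point above $\xi_0$, each with coordinate $u'=u^{1/e}$.

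These are adelic discs of type (b), since $|q|=|u'|^{\kappa e}$. Each has depth $\rho_0/e+2\log n$. The trace of $E$ is zero, so Proposition \ref{fund}, applied to $C'$ over $k'$, gives
\[
\rank E(k'(C'))\ll1+\frac nN\sqrt{[k':\QQ]\,N\log2n}\ll\sqrt{[k':\QQ]\,e\,n\log2n}.\qedhere
\]
\end{proof}

\section{Examples}

\begin{example}
Fix $g$ and $0<\theta<1/2$. Let $f\in\ZZ[t][x]$ be separable of degree $2g+1$ in $x$, of degree at most $d$ in $t$, with coefficients bounded by $\exp(d^\theta)$. The Jacobian $J$ of $y^2=f(x,t)$ over $\QQ(t)$ satisfies $r(J)\ll d^{2(1+\theta)/3}$. For elliptic curves in short Weierstrass form one may take any $0<\theta<1$, and the bound becomes $d^{(1+\theta)/2}$. No prime of good reduction has to be specified.
\end{example}

\begin{example}
Fix a curve over $k(t)$, and let $J_\phi$ be the Jacobian of its pull-back by a rational function $\phi=p/q\in k(t)$ of degree $n\ge1$. After clearing denominators, the new equation has degree $\ll n$ in $t$ and height $\ll h(p,q)+\log3n$. Hence
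\[
r(J_\phi)\ll\bigl(n\,(h(p,q)+\log3n)\bigr)^{2/3},
\]
with the exponent $1/2$ for an elliptic curve. Nothing is assumed about the monodromy group or the branch points of $\phi$.
\end{example}

We finish with two consequences for Conjecture \ref{conjS}.

\begin{corollary}\label{corS}
Conjecture \ref{conjS} holds for the elliptic curves over $k(t)$ that have an equation $y^2=x^3+ax+b$, minimal over $k[t]$, with $h(a,b)\le\cond(E)/(\log\cond(E))^2$.
\end{corollary}

\begin{proof}
Choose $d$ as small as possible. Then $12d$ is the degree of the minimal discriminant on $\PP^1$. Szpiro's inequality for function fields \cite[Theorem 5.1]{HS} gives $12d\le6(\cond(E)-2)$. Now apply Theorem \ref{thmB}.
\end{proof}

\begin{corollary}
Let $E/k(C)$ be non-isotrivial. For every unramified cover $C'\to C$ that is defined over $k$, geometrically connected and Galois over $\bar k$, the pull-back $E'$ of $E$ satisfies
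\[
\rank E'(k(C'))\ll\sqrt{\cond(E')\log2\cond(E')},
\]
with a constant independent of $C'$.
\end{corollary}

\begin{proof}
We have $\cond(E')=n\,\cond(E)\ge n$. Apply Theorem \ref{thmC} with $e=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} F.~Baril Boudreau, J.~Gillibert and A.~Levin, \emph{Arithmetic rank bounds for abelian varieties over function fields}, arXiv:2310.01549.

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{Br} A.~Brumer, \emph{The average rank of elliptic curves I}, Invent. Math. \textbf{109} (1992), 445--472.

\bibitem{Bu} P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{Co} B.~Conrad, \emph{Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem}, Enseign. Math. \textbf{52} (2006), 37--108.

\bibitem{CDMZ} P.~Corvaja, J.~Demeio, D.~Masser and U.~Zannier, \emph{On the torsion values for sections of an elliptic scheme}, J. Reine Angew. Math. \textbf{782} (2022), 1--41.

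\bibitem{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem{DM} L.~DeMarco and N.~M.~Mavraki, \emph{Variation of canonical height and equidistribution}, Amer. J. Math. \textbf{142} (2020), 443--473.

\bibitem{DM2} L.~DeMarco and N.~M.~Mavraki, \emph{Elliptic surfaces and intersections of adelic $\RR$-divisors}, arXiv:2012.14529.

\bibitem{DR} B.~Dwork and P.~Robba, \emph{On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. \textbf{256} (1979), 199--213.

\bibitem{El} J.~S.~Ellenberg, \emph{Selmer groups and Mordell--Weil groups of elliptic curves over towers of function fields}, Compos. Math. \textbf{142} (2006), 1215--1230.

\bibitem{ET} P.~Erd\H os and P.~Tur\'an, \emph{On the distribution of roots of polynomials}, Ann. of Math. \textbf{51} (1950), 105--119.

\bibitem{Fa} G.~Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. \textbf{119} (1984), 387--424.

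\bibitem{FRL} C.~Favre and J.~Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

\bibitem{GL} J.~Gillibert and A.~Levin, \emph{Descent on elliptic surfaces and arithmetic bounds for the Mordell--Weil rank}, arXiv:1808.08938.

\bibitem{Guo} R.~Guo, \emph{An integration formula of Chern forms on quasi-projective varieties}, arXiv:2309.03692.

\bibitem{HP} M.~Hindry and A.~Pacheco, \emph{Sur le rang des jacobiennes sur un corps de fonctions}, Bull. Soc. Math. France \textbf{133} (2005), 275--295.

\bibitem{HS} M.~Hindry and J.~H.~Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. \textbf{93} (1988), 419--450.

\bibitem{Ke} K.~S.~Kedlaya, \emph{$p$-adic differential equations}, Cambridge University Press, 2010.

\bibitem{Na} K.~Nagao, \emph{$\QQ(T)$-rank of elliptic curves and certain limit coming from the local points}, Manuscripta Math. \textbf{92} (1997), 13--32.

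\bibitem{Ogg} A.~P.~Ogg, \emph{Cohomology of abelian varieties over function fields}, Ann. of Math. \textbf{76} (1962), 185--212.

\bibitem{Pa1} A.~Pacheco, \emph{On the variation of the rank of Jacobian varieties on unramified abelian towers over number fields}, arXiv:math/0310123.

\bibitem{Pa2} A.~Pacheco, \emph{Selmer groups of abelian varieties in extensions of function fields}, arXiv:math/0601580.

\bibitem{RS} M.~Rosen and J.~H.~Silverman, \emph{On the rank of an elliptic surface}, Invent. Math. \textbf{133} (1998), 43--67.

\bibitem{Si1} J.~H.~Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Springer, 1994.

\bibitem{Si2} J.~H.~Silverman, \emph{A bound for the Mordell--Weil rank of an elliptic surface after a cyclic base extension}, J. Algebraic Geom. \textbf{9} (2000), 301--308.

\bibitem{Si3} J.~H.~Silverman, \emph{The rank of elliptic surfaces in unramified abelian towers}, J. Reine Angew. Math. \textbf{577} (2004), 153--169.

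\bibitem{Ul1} D.~Ulmer, \emph{Elliptic curves with large rank over function fields}, Ann. of Math. \textbf{155} (2002), 295--315.

\bibitem{Ul2} D.~Ulmer, \emph{Elliptic curves and analogies between number fields and function fields}, in Heegner points and Rankin $L$-series, MSRI Publ. \textbf{49} (2004), 285--315.

\bibitem{YZ} X.~Yuan and S.-W.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem{ab} \emph{Mordell--Weil groups over unramified abelian extensions of function fields}, preprint, arXiv:2612.22835.

\end{thebibliography}

\end{document}
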